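\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
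\DeclareMathOperator{\Supp}{Supp}

\title{$p$-adic rigidity and Jannsen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Bloch--Kato Selmer group of a strongly irreducible, regular, polarisable automorphic Galois representation vanishes when its Hodge--Tate weights are positive. Dually, $H^2$ vanishes as predicted by Jannsen. The rank, the CM base field and the prime $p$ are arbitrary, and there is no residual hypothesis and no ordinarity or finite slope hypothesis. A nonzero class would place an Eisenstein point in a $p$-adic family on a definite unitary group, of a kind that we show cannot exist.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Jannsen's conjecture}
Let $Y$ be a smooth projective variety over a number field $F$, and $S$ a finite set of places containing those above $p$ and those of bad reduction. Jannsen \cite{Jan89} conjectured that
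\begin{equation}\label{eq:J}
H^2\bigl(G_{F,S},H^i(Y_{\overline F},\Q_p(j))\bigr)=0\qquad\text{for } j>i+1.
\end{equation}
Give the cyclotomic character $\epsilon$ Hodge--Tate weight $-1$. Then $V=H^i(Y_{\overline F},\Q_p(j))^\vee(1)$ has positive Hodge--Tate weights, and the global content of \eqref{eq:J} is that $H^1(G_{F,S},V)$ has no nonzero locally trivial class. This is also predicted by the Bloch--Kato conjecture.

The case $i=0$ is Soul\'e's theorem \cite{Sou81}. For a modular form and a fixed $p$, Kato's Euler system \cite{Kat04} gives the vanishing for all but finitely many $j$, the exceptions being governed by $p$-adic $L$-values outside the range of interpolation. The situation is similar for Hecke characters of imaginary quadratic fields; see \cite{Kin01} and the survey \cite{Bar07}. In arbitrary rank, the Taylor--Wiles method has given the vanishing of adjoint Selmer groups \cite{NT23,ACHTW26}, where the motivic weight is zero.

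\subsection{Automorphic Galois representations}
Let $F$ be a CM field, possibly totally real. We call $V:G_F\to\GL_n(\overline\Q_p)$ \emph{potentially automorphic} if, over some finite CM extension, it is the representation $r(\pi)$ attached to a regular algebraic, cuspidal, polarisable automorphic representation $\pi$ of $\GL_n$ \cite[\S2.1]{BLGGT14}. It is \emph{strongly irreducible} if it is irreducible on every open subgroup.

\begin{thm}\label{thm:main}
Let $F$ be a CM field and $p$ any prime. Let $V$ be a strongly irreducible, potentially automorphic $p$-adic representation of $G_F$ whose Hodge--Tate weights are all positive. Then
\[
H^1_f(F,V)=0\qquad\text{and}\qquad H^2(G_{F,S},V^\vee(1))=0
\]
for every finite set $S$ containing the places above $p$ and those where $V$ ramifies.
\end{thm}

For example, the theorem applies at every prime to the twists with positive Hodge--Tate weights of all symmetric powers of a non-CM regular algebraic Hilbert newform.

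\begin{cor}\label{cor:main}
Let $p$ be any prime.
\begin{enumerate}
\item Conjecture \eqref{eq:J} holds in every degree for every power of an elliptic curve over a totally real field.
\item If $F$ is imaginary and $V=r(\pi)$ is as in Theorem~\ref{thm:main}, then
\[\dim H^1_f(F,V^\vee(1))=n[F:\Q]/2=\operatorname{ord}_{s=0}L(V,s).\]
\item The weak Leopoldt conjecture holds for every strongly irreducible, potentially automorphic $V$: if $T\subset V$ is a stable lattice, then $H^2(G_{F(\mu_{p^\infty}),S},V/T)=0$.
\end{enumerate}
\end{cor}

\begin{rem}
We prove nothing about the boundary twist $j=i+1$, or about the range $i+1>2j$ that Jannsen also considers. Proposition~\ref{prop:classical}(2) uses the multiplicity formula for generic parameters of unitary groups \cite{KMSW14}, whose remaining inputs are supplied by the preprints \cite{AGIKMS,HD26}.
\end{rem}

\subsection{Method of proof}
After base change we have $V^c\simeq V^\vee\otimes\epsilon^{-m}$. We consider the Eisenstein point $x=1\oplus V\oplus\epsilon^{-m}$ and a definite unitary group in $n+2$ variables. Only the two characters are required to be ordinary, which is why $V$ can be arbitrary at $p$. Our families ramify at limits of primes $q\to1$. A family is \emph{marked} if at each such prime a generator of inertia acts as $1+t\,\mathrm{Frob}_q$ with $t$ a scalar.

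Since $x$ is not classical, it lies on no irreducible marked automorphic family (Theorem~\ref{thm:rigid}). A nonzero Selmer class produces an irreducible marked Galois family through $x$ (Proposition~\ref{prop:family}). It remains to prove that this family is automorphic. The Eisenstein family through $x$ crosses an endoscopic family, which is automorphic. We raise the level of the latter using a version of Ihara's lemma in which the prime may be chosen (Lemma~\ref{lem:Ihara}). We then carry automorphy across reducible points by a lifting lemma (Lemma~\ref{lem:lift}). These two lemmas are the main new ingredients.

Deforming a nonsplit extension and bounding the reducible locus is the method of Skinner--Wiles \cite{SW99}. Patched Galois groups and repeated patching appear, for $\GL_2$, in the work of Dotto--Thorne \cite{DT26}, which is the closest to ours in technique. Patching away from the residual representation is developed in \cite{Pan22,NT23}, and the use of ultrafilters follows \cite{Sch18,Swe20}. Lifting with trivial primes comes from \cite{HR08,FKP22}, and the treatment of reducibility and monodromy from \cite{BC09}. The passage from Ihara's lemma to level raising is Ribet's \cite{Rib84}. At a prescribed prime, Ihara's lemma is a conjecture of \cite{CHT08}; see \cite{Yan25} for recent progress.

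\subsection{Structure of the paper}
Section~\ref{s:prelim} contains the Galois-theoretic preliminaries and \S\ref{s:Hecke} the automorphic ones. Families are defined in \S\ref{s:families}, and the rigidity of $x$ is proved in \S\ref{s:rigid}. Section~\ref{s:pseudo} proves that irreducible families through $x$ are automorphic, and \S\ref{s:end} deduces the main results.

\section{Preliminaries}\label{s:prelim}

\subsection{Reductions}
The coefficient field $E/\Q_p$, with ring of integers $\cO$, is enlarged whenever necessary. By \cite[Thm.~2.1.1]{BLGGT14} and \cite{Car}, $r(\pi)$ is de Rham with distinct Hodge--Tate weights at each embedding. It is pure and satisfies local--global compatibility at every finite place, and its conjugate self-duality is given by a symmetric pairing.

Restriction to a finite extension is injective on cohomology, and $r(\pi)$ remains automorphic over a solvable CM extension on which it is irreducible \cite[Lem.~2.2.2]{BLGGT14}. To prove that $H^1_f(F,V)=0$ we may therefore assume the following, where $N=n+2$ and $f=[F^+:\Q]$.
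\begin{itemize}
\item $V=r(\pi)$, $\mu_{2p}\subset F$, and $F/F^+$ is unramified at all finite places.
\item $V^c\simeq V^\vee\otimes\epsilon^{-m}$, and $V$ is semistable at all finite places. The places above $p$ and those where $V$ ramifies are split over $F^+$.
\item There is a character $\eta$, crystalline at $p$ and unramified elsewhere, with $\eta\eta^c=\epsilon^{N-1-m}$.
\end{itemize}
One further quadratic base change is made in Proposition~\ref{prop:classical}.

The Hodge--Tate weights of $V$ lie in $[1,m-1]$, so $m\geq n+1$. By purity all Frobenius weights of $V$ are at least $m-n+1>0$. Hence
\begin{equation}\label{eq:local}
H^0(F_v,V)=H^1_f(F_v,V)=0\quad\text{for every finite place }v.
\end{equation}
If $V$ is a Tate twist of a character of finite order, the theorem is Soul\'e's. We exclude this case, so that $m\geq3$ and $V$ is irreducible and nontrivial on $G_{F(\mu_{p^\infty})}$.

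From now on $S$ consists of the places of $F^+$ above $p$, those where $V$ ramifies, and one more split place $v_a$. For each split place $v$ that we use, we choose a place of $F$ above it and write $G_v$ for its decomposition group.

\subsection{Polarised representations}
Let $\Gamma$ be $G_{F^+}$ or one of the groups of \S\ref{s:patched}, with index two subgroup $\Gamma_F$. A \emph{polarised representation} is a representation $\rho$ of $\Gamma_F$ with a symmetric pairing identifying $\rho^c$ and $\rho^\vee\otimes\epsilon^{-m}$. Equivalently, it is a totally odd homomorphism from $\Gamma$ to the group $\mathcal G_N$ of \cite[\S2.1]{CHT08}. Then $\ad\rho$ is a $\Gamma$-module, self-dual under the trace form.

Say that an irreducible representation $W$ of $\Gamma_F$ has \emph{weight} $w$ if $\det W\cdot\det W^c\cdot\epsilon^{w\dim W}$ has finite order.

\begin{lemma}\label{lem:inflation}
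Let $\varrho$ be a finite-dimensional $p$-adic representation of $\Gamma$, and $\mathfrak u$ the Lie algebra of the kernel of $\varrho(\Gamma)\to\varrho^{\mathrm{ss}}(\Gamma)$. Let $M$ be a representation of $\varrho(\Gamma)$ whose constituents have nonzero weights, different from those of $\mathfrak u\otimes E$. Then $H^1(\Gamma,M)\to\Hom(\ker\varrho,M)$ is injective.
\end{lemma}
\begin{proof}
We must show that $H^1(\varrho(\Gamma),M)=0$, and may assume $M$ irreducible. There is no nonzero equivariant map $\mathfrak u\to M$. The Lie algebra of $\varrho^{\mathrm{ss}}(\Gamma)$ is reductive and acts semisimply on $M$ without invariants, so its cohomology with coefficients in $M$ vanishes.
\end{proof}

Fix a square root $\epsilon^{-m/2}$ factoring through the cyclotomic $\Z_p$-extension of $F$. For characters $\kappa_1,\kappa_2$ of the anticyclotomic $\Z_p^f$-extension, consider the polarised representations
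\[
x=1\oplus V\oplus\epsilon^{-m},\qquad
z(\kappa_1,\kappa_2)=\epsilon^{-m/2}\kappa_1\oplus V\oplus\epsilon^{-m/2}\kappa_2 .
\]
We call $z(\kappa_1,\kappa_2)$ \emph{algebraic} if its two characters are de Rham, with Hodge--Tate weights $0$ and $m$ respectively at the chosen places above $p$. Algebraic points exist, and are Zariski dense since they are stable under twists of finite order. Fix one, $z_0$. Fix also $x_0=z(\kappa,\kappa)$ such that $\epsilon^{-m/2}\kappa$ is not Hodge--Tate at any $v\mid p$ and $H^2(G_{v_a},\ad x_0)=0$. The last condition is open, and holds by purity when $\epsilon^{-m/2}\kappa$ is de Rham.

The weights of $\ad x$ and $\ad x_0$ lie in $m\Z$. Since $m\geq3$,
\begin{equation}\label{eq:weights}
\text{for }o\in\{x,x_0\},\text{ the modules }\ad o\text{ and }\ad o(1)\text{ have no weight in common.}
\end{equation}

\subsection{Patched Galois groups}\label{s:patched}
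Fix a nonprincipal ultrafilter on the natural numbers. Limits in $i$ and the words ``almost all $i$'' refer to it. An \emph{auxiliary prime} is a sequence $q=(q_i)$ of split places outside $S$ whose norms tend to $1$ in $\Z_p$, taken up to equality for almost all $i$.

Let $Q$ be a finite set of auxiliary primes. Let $G_i$ be the quotient of $G_{F^+,S\cup Q_i}$ in which the kernel of the semisimple reduction of $x$ is replaced by its maximal pro-$p$ quotient. The $G_i$ have a bounded number of generators. We can therefore write them as quotients of one finitely generated, virtually pro-$p$ group $\mathfrak F$, compatibly with the residual representation and with maps $G_v\to\mathfrak F$ for $v\in S$. Let $\Gamma_Q$ be the quotient of $\mathfrak F$ whose finite quotients are those factoring through $G_i$ for almost all $i$. It is independent of $\mathfrak F$. Put $H_Q=\Gamma_{Q,F}\cap\ker\epsilon$.

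Each $q\in Q$ has a decomposition group $G_q=\Z_p\times\widehat\Z$, generated by an inertia element $\sigma_q$ and a Frobenius $\varphi_q$. We include these among the generators of $\mathfrak F$. For $Q\subset Q'$, the group $\Gamma_Q$ is the quotient of $\Gamma_{Q'}$ by the new inertia elements. By Chebotarev's theorem, every element of $H_Q$ is the Frobenius of infinitely many new auxiliary primes.

For a finite $p$-primary $\Gamma_Q$-module $M$, the groups $H^j(G_{F^+,S\cup Q_i},M)$ have bounded order. Let $H^j(\Gamma_Q,M)$ be their ultraproduct; for $j\leq1$ this is the usual group cohomology. By taking inverse limits and inverting $p$ or $s$, we extend the definition to coefficients in $E$, in complete local $E$-algebras, and in $E((s))$. These operations are exact, so local duality, the Poitou--Tate sequence and the Greenberg--Wiles formula hold for $\Gamma_Q$. Suitably normalised, the local pairing at $q$ of cocycles $\psi,w$ is
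\[
\langle\psi(\varphi_q),w(\sigma_q)\rangle-\langle\psi(\sigma_q),w(\varphi_q)\rangle
\]
when $G_q$ acts trivially, and also when the module and $\psi$ are unramified.

\begin{lemma}\label{lem:presentation}
Let $\rho$ be an $N$-dimensional polarised representation of $\Gamma_Q$ over $E$ with $H^0(\Gamma_Q,\ad\rho(1))=0$. Let $S\subset\Sigma\subset S\cup Q$ and let $A$ be a complete Noetherian local $E$-algebra. Fix a lift of $\rho|_{G_v}$ to $A$ for $v\in\Sigma$. For $q\in Q\setminus\Sigma$ fix a deformation condition, formally smooth over $A$, with tangent space $L_q$. Let $\cW$ be the dual of the space of classes in $H^1(\Gamma_Q,\ad\rho(1))$ orthogonal to all $L_q$.

The lifts of $\rho$ satisfying these conditions, together with identifications with the fixed lifts at $\Sigma$, are represented by $A[[y_1,\dots,y_g]]/(\Theta)$. Here $\Theta\in\cW\otimes A[[y]]$ computes the obstruction class of each small extension, and
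\[
g-\dim\cW=N^2-f\tbinom N2+\sum_{q\in Q\setminus\Sigma}\bigl(\dim L_q-h^0(G_q,\ad\rho)\bigr).
\]
\end{lemma}
\begin{proof}
This is the usual presentation relative to local lifts \cite[\S\S2.2--2.3]{CHT08}. It applies to $\Gamma_Q$ because a representation over a finite ring is a representation of $G_i$ for almost all $i$, and its obstruction class is the limit of the obstruction classes for these $i$. One passes to Artinian $E$-algebras by choosing orders and reducing modulo $p^k$.
\end{proof}

A matrix is \emph{regular} if its eigenvalues are distinct. A sum $\rho=\bigoplus\rho_b$ of irreducible representations of $\Gamma_{Q,F}$, its \emph{blocks}, is \emph{large} if for each $b$ the matrices $\rho_b(\gamma)$, with $\gamma\in H_Q$ regular on every block, span the full matrix algebra.

\begin{lemma}\label{lem:TW}
Let $\rho$ be a large sum of polarised blocks over $E$ or $E((s))$. There are finitely many $\gamma\in H_Q$, regular on every block, such that for each $b$ the functionals $\psi\mapsto\tr(\psi(\gamma)\rho_b(\gamma))$ have no nontrivial common zero in $H^1(\Gamma_Q,\ad\rho_b(1))$.
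\end{lemma}
\begin{proof}
Let $\psi\neq0$. Its restriction to $H_Q$ is nonzero, because the abelian group $\Gamma_Q/H_Q$ acts by a nontrivial character on the scalars in $\ad\rho_b(1)$. Let $\mathbf H$ be the Zariski closure of $(\psi,\rho)(H_Q)$ in $\ad\rho_b\rtimes\prod\GL(\rho_{b'})$, and $U=\mathbf H\cap\ad\rho_b$. As $\mathbf H/U$ is reductive, $U$ is a nonzero subspace. Choose $\gamma_0\in H_Q$, regular on every block, with $\tr(U\rho_b(\gamma_0))\neq0$. The open subset of $\mathbf H$ where all blocks are regular and $\tr(\psi\rho_b)\neq0$ meets $U\gamma_0$, so it meets the image of $H_Q$.
\end{proof}

A set of new auxiliary primes with these Frobenius elements is a \emph{Taylor--Wiles set} for $\rho$.

\subsection{Local conditions}
Representations of $G_v$ with a given residual pseudocharacter form a scheme of finite type over the pseudodeformation ring, and the semistable locus of a given Hodge type is closed in its generic fibre \cite{WE18}. We define reduced closed subschemes $\cX_v$ of the $N$-dimensional generic fibres.
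\begin{itemize}
\item For $v\mid p$ we adjoin two characters $\xi_1,\xi_2$ of $G_v$. We require a stable line, acted on by $\xi_1$, inside a stable hyperplane with quotient $\xi_2$. The middle piece must be semistable with the Hodge--Tate weights of $V$. For $x$ and $z(\kappa_1,\kappa_2)$, the $\xi_j$ are the first and last summands.
\item At $v_a$ there is no condition.
\item At the other $v\in S$, inertia is unipotent and the monodromy operator lies in the closure of the conjugacy class of that of $x$.
\end{itemize}
For $q\in Q$, let $\cX_q$ be the variety of commuting pairs $(\varphi,\sigma)$ in $\GL_N$. Put $e_v=N^2+[F^+_v:\Q_p]\bigl(\binom N2+2\bigr)$ for $v\mid p$, $e_v=N^2$ for the other $v\in S$, and $e_q=N^2+N$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item For $v\in S$, the scheme $\cX_v$ is smooth at $z_0$, normal at $x$, and analytically irreducible at $x_0$. It has dimension $e_v$ at these points.
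\item The variety $\cX_q$ is irreducible of dimension $e_q$. It is smooth where $\varphi$ is regular, and analytically irreducible where $1,\varphi,\sigma$ are linearly dependent.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At $v_a$ we have $H^2(G_v,\ad)=0$ at all three points. At the other $v\nmid p$, the locus with maximal monodromy is a smooth homogeneous bundle of dimension $N^2$ over the nilpotent orbit.

Let $v\mid p$ and consider deformations equipped with a flag. The graded pieces deform smoothly, since $V$ is pure \cite[\S1.2]{All16}. The remaining obstructions lie in $H^2(G_v,\mathfrak n)$, where $\mathfrak n$ is the nilradical of the stabiliser of the flag, and the expected dimension is $e_v$. This group vanishes at $z_0$ by purity, and at $x_0$ by the choice of $\kappa$. At $x_0$ the flags form a projective line. Over the completed local ring the scheme of flags is thus proper, regular and connected, and it maps injectively where $\xi_1\neq\xi_2$. This proves the claim for $x_0$. At $z_0$ and $x$ the flag is unique, also infinitesimally, as the Hodge--Tate weights are distinct. So it suffices to study the flagged ring at $x$.

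There the obstruction group is dual to $H^0(G_v,V(1))\oplus H^0(G_v,V^\vee(1-m))$, and each summand has dimension at most one. A nonzero first summand gives one equation, involving only $\xi_1$, the middle piece and the extension between them. Its quadratic part contains the cup product $H^1(G_v,E)\times H^1(G_v,V^\vee)\to H^2(G_v,V^\vee)$. This has rank at least two: the kernel of $V^\vee\to E(1)$ has no Hodge--Tate weight $-1$, so $H^1(G_v,V^\vee)\to H^1(G_v,E(1))$ is onto. The second summand behaves in the same way, with $\xi_2$ and the other extension. The Jacobian therefore drops rank only in codimension at least four in the ambient space. The ring is a complete intersection, regular in codimension one, hence normal.

(2) Irreducibility is classical \cite{Ric79}, and smoothness at regular $\varphi$ is clear. Work in the variety of all commuting pairs of matrices. An affine substitution moves a dependent pair to a pair $(\varphi,0)$. Grade the coordinate ring by the degree in the second matrix. Its normalisation is graded, and elements of positive degree vanish over the locus $\sigma=0$. The degree zero part is integral over the coordinate ring of $M_N$, and equals it because the generic fibre over $M_N$ is an affine space. So the normalisation has a single point over $(\varphi,0)$.
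\end{proof}

Near $z_0$, the same argument applies to deformations with values in a Levi subgroup $L$ containing the image. These spaces are smooth, and in the formula for $e_v$ one replaces $N^2$ by $\dim L$ and $\binom N2$ by $(\dim L-N)/2$.

\section{The Hecke algebra and Hecke operators}\label{s:Hecke}

\subsection{Ordinary forms}
Let $G/F^+$ be the unitary group of the form $\sum a_ja_j^c$ on $F^N$. It is compact at infinity and unramified at every finite place. For a finite set $T$ of split places outside $S$, we use the following level.
\begin{itemize}
\item It is hyperspecial outside $S\cup T$, and so small at $v_a$ that all arithmetic stabilisers are trivial.
\item At the other $v\in S$ prime to $p$, it is the parahoric whose type is the transpose of the Jordan type of the monodromy of $x$.
\item At $q\in T$, it is the kernel of the map from the Iwahori subgroup to $\Delta_q$, the maximal $p$-quotient of $(k(q)^\times)^N$.
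\item At $v\mid p$, it consists of the elements of the Iwahori subgroup that modulo $p^b$ lie in the parabolic $P$ of type $(1,n,1)$ and have first and last diagonal entries $1$.
\end{itemize}
We fix the algebraic coefficient system for which the representations $\rho_\Pi=r(\Pi)\otimes\eta$ have the Hodge--Tate weights of $x$. Take the $P$-ordinary forms with $p$-divisible coefficients, let $b\to\infty$, and localise at the maximal ideal defined by $x$. Let $M_T$ be the Pontryagin dual.

Let $\Lambda=\cO[[(1+p^2\cO_{F^+}\otimes\Z_p)^2]]$, a power series ring in $2f$ variables, and $\Delta_T=\prod_{q\in T}\Delta_q$. By Hida's control theorem in fixed weight (see \cite[\S2]{Ger19}, and \cite[\S2]{LRZ21} for general parabolics), $M_T$ is finite free over $\Lambda[\Delta_T]$. For a finite $\Lambda[\Delta_T]$-module $D$, the group $\Hom_{\Lambda[\Delta_T]}(M_T,D)$ is the localised ordinary part of the space of forms with coefficients twisted by $D$. In particular, the specialisations at characters of finite order are classical.

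By \cite[Cor.~5.3]{Lab11}, an automorphic representation $\Pi$ of $G$ has a base change that is an isobaric sum of conjugate self-dual discrete representations, compatibly with the local components at split places. If $\Pi$ contributes to $M_T$, then $\rho_\Pi|_{G_v}$ lies in $\cX_v$ for $v\in S$. For $v\nmid p$ this is the usual relation between parahoric invariants and monodromy; cf.\ \cite[\S6.5]{BC09}. For $v\mid p$, ordinarity gives Frobenius eigenvalues of the extreme slopes $0$ and $m$. By weak admissibility they are simple and cut out the flag. The two copies of $F_v^\times$ in the Levi subgroup then act on the ordinary part of $\Pi$ by the scalars given by $\xi_1,\xi_2$. It follows that the algebra generated by these operators, the diamond operators and the unramified Hecke operators at split places is reduced. It carries an $N$-dimensional determinant in the sense of \cite{Che14}.

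\begin{prop}\label{prop:classical}
\begin{enumerate}
\item The point $x$ is not in the support of $M_\emptyset$.
\item After a quadratic base change, every $z(\kappa_1,\kappa_2)$ is in the support of $M_\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Otherwise $x=\rho_\Pi$ for a classical $\Pi$. The weights of $\rho_\Pi$ are a union of progressions of step $2$ centred at $m$. Those of $x$ are $0,m,2m$, and $m\geq3$.

(2) It suffices to treat algebraic points. Such a point defines a generic discrete parameter for $G$ with three summands. Take the member of its packet that is spherical at all inert places. By \cite[Thm.~1.7.1]{KMSW14}, it is automorphic if the product of certain local characters of $\{\pm1\}^3$ is trivial. These characters are trivial at split places, and at inert places outside a finite set $\Sigma$ determined by $G$ and a Whittaker datum. The local parameters at $\Sigma$ and at infinity do not depend on the algebraic point.

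Replace $F$ by $F(\sqrt l)$, where the rational prime $l$ splits completely in $F$ and is a square at the places of $\Sigma$, and pull back all the data. Each local character now occurs twice, so the product is trivial. The resulting representation is generic at $S$, hence has vectors of the required level, and it is $P$-ordinary.
\end{proof}

\subsection{Hecke operators at auxiliary places}\label{s:operators}
Consider forms with coefficients killed by $p^k$, on which $\Delta_q$ acts through a quotient of bounded order. If the norm of $q$ is close enough to $1$, the Iwahori--Matsumoto relations \cite{Vig05} become those of the group $(\Delta_q\times\Z^N)\rtimes S_N$. We obtain commuting diamond operators $s_1,\dots,s_N$ and translations $u_1,\dots,u_N$, permuted by $S_N$. Local--global compatibility for the centre of the Hecke algebra gives, after scaling the $u_j$ by a common unit,
\begin{equation}\label{eq:centre}
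\sum_j s_j^au_j^b=\tr\rho(\sigma_q^a\varphi_q^b).
\end{equation}
At Iwahori level the trace to hyperspecial level is $\sum_{w\in S_N}w$, and the transpose of $u_j$ is a unit multiple of $u_j^{-1}$. Define maps between $N$ copies of the forms of hyperspecial level and the forms of Iwahori level by
\[
\iota(\cF_0,\dots,\cF_{N-1})=\sum_bu_N^b\cF_b,\qquad
\iota'(\cF)=\Bigl(\sum_{w\in S_N}wu_N^b\cF\Bigr)_{0\leq b<N}.
\]

\subsection{Ihara's lemma}
Fix a split place $\ell\notin S$ of degree one, with residue characteristic $l$. The proof below uses Reeder's description of oldforms by Hecke operators of $\GL_{N-1}$ \cite{Ree91}.

\begin{lemma}\label{lem:Ihara}
There is a spherical Hecke operator $\theta$ at $\ell$, nonzero at $z_0$, with the following property. Let $K\lhd K'$ be levels with trivial stabilisers, hyperspecial at $\ell$. Let $L/F$ be a finite Galois extension, unramified above $\ell$ and containing $\mu_{p^k}$, and let $\gamma\in\mathrm{Gal}(L/F(\mu_{p^k}))$. Then there are infinitely many split places $q$ with Frobenius $\gamma$ such that $\theta$ kills $\ker\iota$ and $\operatorname{coker}\iota'$, for forms of level $K'$ with coefficients in any finite $(\cO/p^k)[K'/K]$-module.
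\end{lemma}
\begin{proof}
The transpose of $\iota'$ is $\iota$ for the dual coefficients, up to invertible operators. It is therefore enough to find $\theta$, nonzero at $z_0$ together with its transpose, that kills $\ker\iota$ on functions of level $K$ with values in $\cO/p^k$. The product of $\theta$ and its transpose then has the stated property.

\emph{Step 1: the operator $\theta$.} Let $\mathcal U$ be the compact induction of $\overline\Z_p$ from $\GL_N(\cO_\ell)$ to $\GL_N(F_\ell)$. By the theory of derivatives \cite[\S3.1]{EH14}, every smooth module $\mathcal M$ contains a functorial submodule $\mathcal S(\mathcal M)$ for the mirabolic subgroup. As a $\GL_{N-1}(F_\ell)$-module it is the space of compactly supported Whittaker functions with values in the top derivative of $\mathcal M$. The spherical vectors in the $\GL_N(F_\ell)$-span of $\mathcal S(\mathcal U)$ form an ideal of the spherical Hecke algebra. The unramified representation attached to $z_0$ and its dual are tempered, hence generic, so this ideal contains an element $\theta$ that vanishes at neither.

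Suppose $\theta\cF\neq0$. The map from $\mathcal U$ to functions defined by $\cF$ is then nonzero on $\mathcal S(\mathcal U)$, hence on top derivatives. Using a Whittaker function supported on one suitable double coset, we find for each character $\omega$ of $\cO_\ell^\times$ a vector $e_\omega\in\mathcal U$ that transforms by $\omega\circ\det$ under $\GL_{N-1}(\cO_\ell)$ and satisfies $e_\omega\cF\neq0$.

\emph{Step 2: restriction to a smaller group.} Let $G'\subset G$ be the unitary group of $F^{N-1}$, and $T'_{0,q},\dots,T'_{N-1,q}$ its standard Hecke operators at $q$. The cosets in $T'_{j,q}$ correspond to the subspaces of codimension $j$ containing a fixed line. Decomposing this set into Iwahori orbits shows that, for a suitable choice of Iwahori subgroup, $T'_{j,q}$ acts on spherical vectors as the $j$th elementary symmetric function of $u_1,\dots,u_{N-1}$. After a triangular change of variables, $\iota$ is thus $(\cF_j)\mapsto\sum_jT'_{j,q}\cF_j$, and the last coordinate is unchanged up to sign.

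It suffices to arrange that $\theta\cF_{N-1}=0$ on $\ker\iota$. Indeed, $u_N$ satisfies a monic polynomial of degree $N$ over the spherical Hecke algebra, and $\theta\ker\iota$ is stable under its companion matrix. A stable submodule on which the last coordinate vanishes is zero.

\emph{Step 3: the choice of $q$.} The id\`ele class group of $\mathrm U(1)$ has a quotient $\Z_l$ that is unramified outside $\ell$. The inertia group $I_\ell$ has open image $Z$ in the Galois group of the corresponding extension of $F$. Lift $\gamma$ to $\tilde\gamma\in G_F$.

Fix a tuple with $\theta\cF_{N-1}\neq0$ and a nonempty open set $Z'\subset Z$. Choose a finite order character $\omega$ of $\Z_l$ that takes at least $N$ values on $Z'$. By weak approximation there is $g$ with $g_\ell=1$ and $e_\omega\cF_{N-1}(g)\neq0$. The functions
\[
\phi_j(h)=\omega(\det h)^{-1}(e_\omega\cF_j)(hg)
\]
are automorphic forms on $G'$, spherical at $\ell$, and $\phi_{N-1}\neq0$. The Galois representations for $G'$ at this level are unramified above $\ell$. So if $\mathrm{Frob}_q$ is close enough to $\tilde\gamma\tau$ with $\tau\in I_\ell$, and $q$ avoids a finite set, then $\phi_j'=T'_{j,q}\phi_j$ is independent of $q$ and $\tau$. Moreover $\phi'_{N-1}\neq0$, as $T'_{N-1,q}$ is invertible. If the tuple lies in $\ker\iota$, then
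\[
\sum_j\omega(\tilde\gamma\tau)^j\phi_j'=0 .
\]
Differences of distinct $l$-power roots of unity are $p$-adic units. By Vandermonde's determinant the equation fails for some value of $\omega$ on $Z'$, hence on a nonempty open subset of $Z'$. There are finitely many tuples, so we can shrink $Z'$ until it fails for all of them. Now apply Chebotarev's theorem.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic families}\label{s:families}

\subsection{Galois families}
Let $R$ be the universal deformation ring of the residual determinant of $x$ on $\mathfrak F_F$, together with the characters $\xi_j$ at each $v\mid p$. It is Noetherian \cite{Che14}. A point $\fp$ of $\Spec R[1/p]$ gives a semisimple representation $\rho_\fp$ over the algebraic closure of its residue field. Let $X_Q$ be the set of $\fp$ for which $\rho_\fp$ factors through $\Gamma_{Q,F}$, satisfies $\rho_\fp^c\simeq\rho_\fp^\vee\otimes\epsilon^{-m}$, and lies in $\cX_v$ for $v\in S$.

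The set $X_Q$ is closed, since $\Spec R[1/p]$ is the invariant-theoretic quotient of the scheme of representations \cite{WE18} and the local conditions are closed and invariant. We give it the reduced structure. We have $X_Q\subset X_{Q'}$ for $Q\subset Q'$. The \emph{dimension} of a point is that of its closure, and we put
\[
d_Q=2f+N|Q|.
\]

\begin{defn}
A closed point $y\in X_Q$ is \emph{good} if $\rho_y$ is irreducible, polarised and large, and $\cX_v$ is analytically irreducible of dimension $e_v$ at $\rho_y$ for all $v\in S\cup Q$. An arbitrary point is \emph{good} if the closed points of a dense open subset of its closure are good. A point $\fp$ is \emph{marked} if for each $q\in Q$ there is a scalar $t_q$ with
\[\rho_\fp(\sigma_q)=1+t_q\,\rho_\fp(\varphi_q).\]
\end{defn}

Both properties persist when $Q$ is enlarged, the first by Lemma~\ref{lem:local}(2). The marked locus is closed. On it $t_q=\frac1N\tr\rho(\sigma_q\varphi_q^{-1}-\varphi_q^{-1})$ is a regular function that vanishes at $x$. An \emph{arc} through a polarised representation $o$ is a polarised deformation of $o$ to $E[[s]]$.

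\begin{lemma}\label{lem:arcs}
Suppose that $\fp\in X_Q$ specialises to $o\in\{x,x_0,z_0\}$.
\begin{enumerate}
\item If $\rho_\fp$ is irreducible, then every dense open subset of the closure of $\fp$ contains the generic point of an arc through $o$.
\item If $o=z_0$, or if $o=x$ and $\rho_\fp$ is irreducible, then $\rho_\fp$ is a large sum of polarised blocks.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a map $R\to E[[s]]$ centred at $o$ with generic point in the given open set. After a finite extension of $E((s))$, the associated representation has a stable self-dual lattice. After a further ramified extension, rescaling along a stable isotropic flag makes the reduction semisimple. The pairing is symmetric, because this is so on the constituent $V$, which has multiplicity one. Finally, a semisimple representation has at most one polarisation up to isomorphism over $\overline\Q_p$.

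(2) If $o=z_0$, a block and its conjugate dual have the same specialisation, so they coincide. The pairing is symmetric by the argument in (1). In both cases the constituents of $o$ remain irreducible and distinct on every open subgroup. If a block split on a normal subgroup of finite index, its summands would be conjugate and so would have the same specialisation. This is impossible, so the blocks are strongly irreducible. By Sen's theorem every open subgroup contains an element that is regular at $o$, hence at $\fp$. The derived group of the connected monodromy group of $\rho_\fp$ therefore acts irreducibly on each block, and its general element is regular on each block. It lies in the Zariski closure of $\rho_\fp(H_Q)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $y\in X_Q$ be a closed point at which $\rho_y$ is a large sum of distinct polarised blocks. Let $Q'$ be the union of $Q$ and a Taylor--Wiles set for $\rho_y$. The following hold for the completions at $y$, after adjoining framing variables.
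\begin{enumerate}
\item If $\rho_y$ is irreducible, then $X_{Q'}$ is formally smooth over $\prod_{v\in S\cup Q}\cX_v$. It is equidimensional of dimension $d_{Q'}$ if each $\cX_v$ is so of dimension $e_v$. The marked locus is formally smooth over the product of the $\cX_v$, $v\in S$, and the spaces of pairs $(\varphi_q,t_q)$, $q\in Q$.
\item Suppose $y$ is a general point in the closure of a point that specialises to $z_0$. Let $Z$ be the locus in $X_{Q'}$ with as many blocks as $y$. Then $Z$ is equidimensional of dimension $d_{Q'}$, and is flat over the product of the commuting varieties of the blocks at each $q\in Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
At an irreducible point, deformations of the pseudocharacter are deformations of the representation. Apply Lemma~\ref{lem:presentation} with $\Sigma=S\cup Q$. At a new prime both the unrestricted and the marked condition are smooth. A class orthogonal to the marked condition is unramified and satisfies $\tr(\psi(\varphi_q)\rho(\varphi_q))=0$. So $\cW=0$ in both cases, and the dimension formula gives (1). In (2), $Z$ is cut out by the total reducibility ideal, and on it the pseudocharacter is uniquely a sum of deformations of the blocks \cite[Prop.~1.5.1]{BC09}. The same argument then applies to the Levi subgroup, by the remark after Lemma~\ref{lem:local}.
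\end{proof}

\subsection{Automorphic families}
The ranks of the modules $M_i=M_{Q_i}$ need not be bounded, so we patch a Koszul complex of eigenforms.

Let $\Lambda_Q$ be the power series ring over $\Lambda$ in $N|Q|$ variables. Map it to $R$ by the characters $\xi_j$ and the coefficients of the characteristic polynomials of the $\sigma_q-1$. These coefficients act on $M_i$ as the elementary symmetric functions of the $s_j-1$. A power series ring is free over its subring of symmetric functions, so for each $k$ the module $M_i/\fm_{\Lambda_Q}^k$ is free over $\Lambda_Q/\fm_{\Lambda_Q}^k$ for almost all $i$.

Choose a surjection $B=\Lambda_Q[[X_1,\dots,X_r]]\to R$, so that $\dim B[1/p]=d_Q+r$. For a finitely generated $B$-module $D$, put
\[
C^0(D)=\varprojlim_k\ \prod\nolimits^{\mathrm{ult}}_i\Hom_{\Lambda_Q}(M_i,D/\fm_B^kD),
\]
where $\prod^{\mathrm{ult}}$ is the ultraproduct. By a diagonal argument, every element is represented by a sequence of forms with values in $D/\fm_B^{k_i}D$, where $k_i\to\infty$ as slowly as we like. The functor $C^0$ is exact, by freeness and the Artin--Rees lemma.

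Each $X_j$ acts on $C^0(D)$ through $M_i$ and through $D$. Let $C_Q(D)$ be the Koszul complex on the $r$ differences, in degrees $[0,r]$, with $B$ acting through $D$. Then $C_Q(B)$ is a complex of flat modules, $C_Q(D)=C_Q(B)\otimes_BD$, and $H^0C_Q(D)$ is a module of eigenforms with coefficients in $D$. The two actions of any element of $B$ are homotopic, by divided differences.

\begin{defn}
Let $\Supp_Q$ be the set of primes $\fp\not\ni p$ of $B$ at which $C_Q(B)_\fp$ is not acyclic. A point $\fp$ is \emph{automorphic of level $Q$} if $H^0C_Q(B/\fp)\neq0$. A point of $X_Q$ is \emph{pro-automorphic} if it lies in $\Supp_{Q'}$ for some $Q'\supset Q$.
\end{defn}

The module $H^0C_Q(B/\fp)$ is torsion-free over $B/\fp$, so automorphic points lie in $\Supp_Q$. The set $\Supp_Q$ is stable under specialisation.

\begin{lemma}\label{lem:support}
\begin{enumerate}
\item $\Supp_Q$ is contained in $X_Q$ and is independent of $\mathfrak F$ and $B$.
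\item For a new prime $q$, the support defined by Iwahori level at $q$ contains $\Supp_Q$ and is contained in $\Supp_{Q\cup\{q\}}$.
\item A minimal prime in $\Supp_Q$ has dimension at least $d_Q$, and is automorphic if equality holds. The bound holds for any exact $B$-linear functor to complexes in degrees $[0,r]$.
\item Let $\mathcal E\subset H^0C_Q$ be the common kernel of a set of natural $B$-linear endomorphisms. If $\fq\subset\fp$ and $\mathcal E(B/\fq)\neq0$, then $\mathcal E(B/\fp)\neq0$. In particular, specialisations of automorphic points are automorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $h\in B$ is a limit of elements $h_i$ killing $M_i$, the homotopies for the $h_i$ show that $h$ kills the cohomology of $C_Q(B)$. Such elements cut out $X_Q$, because the Hecke algebras are reduced and their points satisfy the local conditions. Two presentations are compared by adjoining variables $X'$ that act on $M_i$ as series $h_i(X)$, with limit $h$. A change of basis replaces the new Koszul operator by the nonzerodivisor $X'-h$ of $B[[X']]$. So the complex only changes by a shift, up to quasi-isomorphism.

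(2) Hyperspecial level is a direct summand of Iwahori level after inverting $p$, since the index tends to $N!$. If $D$ is killed by the $N$ new variables of $\Lambda_{Q\cup\{q\}}$, then filtering the coinvariant algebra of $S_N$ filters $C_{Q\cup\{q\}}(D)$ by $N!$ copies of the Iwahori complex. After localisation, the lowest nonzero cohomology group of the latter injects into the cohomology of the former.

(3) This is the argument of \cite[Lem.~6.2]{CG18}. Let $\fq$ be minimal, of height $h$, and put $C=C_Q(B)_\fq$. Its cohomology is $\fq$-power torsion, so $C$ is quasi-isomorphic to $C\otimes H^h_\fq(B_\fq)[-h]$. Hence $h\leq r$. If $h=r$, then $H^0(C\otimes H^h_\fq(B_\fq))\neq0$. The local cohomology module is a union of modules of finite length, so left exactness gives $H^0C_Q(B/\fq)\neq0$.

(4) The symbolic powers $\fp^{(j)}$ in the complete domain $B/\fq$ have zero intersection, so tend to zero by Chevalley's lemma. A nonzero element of $\mathcal E(B/\fq)$ thus stays nonzero modulo some $\fp^{(j)}$. That quotient is filtered by submodules of free $B/\fp$-modules, and $\mathcal E$ is left exact.
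\end{proof}

\begin{prop}\label{prop:propagate}
Let $y\in\Supp_Q$ be a good closed point, and $Q'$ the union of $Q$ and a Taylor--Wiles set for $\rho_y$. Then every point of $X_{Q'}$ that specialises to $y$ is automorphic of level $Q'$. Hence a point that specialises to a good pro-automorphic point is pro-automorphic.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:smooth}(1), exactly one component of $X_{Q'}$ passes through $y$, and it has dimension $d_{Q'}$. By Lemma~\ref{lem:support}, its generic point is a minimal prime of $\Supp_{Q'}$ and is automorphic.
\end{proof}

\section{Rigidity of the Eisenstein point}\label{s:rigid}

\begin{thm}\label{thm:rigid}
No good, marked, pro-automorphic point specialises to $x$.
\end{thm}
\begin{proof}
Suppose $\fp\in\Supp_Q$ is such a point. Choose a good closed point $y$ in its closure and enlarge $Q$ by a Taylor--Wiles set for $\rho_y$. By Lemma~\ref{lem:smooth}(1), the marked locus has one component through $y$, and every $\varphi_q$ is regular at its generic point $\fq$. Then $\fq$ specialises to $\fp$, hence to $x$, and is automorphic by Proposition~\ref{prop:propagate}.

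Extend scalars in $H^0C_Q(B/\fq)$ to the algebraic closure of the residue field of $\fq$, and fix $q\in Q$. By \eqref{eq:centre} with $a=0$, the $u_j$ are simultaneously diagonalisable, and their joint eigenvalues are the orderings of the distinct eigenvalues of $\rho_\fq(\varphi_q)$. By \eqref{eq:centre} with $a=1$ and Vandermonde's determinant, $s_j=1+t_qu_j$. The group $S_N^Q$ permutes the joint eigenspaces freely, so it has a nonzero invariant vector. There is therefore a nonzero $\cF\in H^0C_Q(B/\fq)$ such that, at every $q\in Q$,
\[
w\cF=\cF\quad(w\in S_N),\qquad (s_j-1-t_qu_j)\cF=0\quad(1\leq j\leq N).
\]
Clear the denominator $N$ in $t_q$. Lemma~\ref{lem:support}(4) gives a nonzero eigenform at $x$ satisfying the same equations. There $t_q=0$, so this eigenform has Iwahori level. Its trace to hyperspecial level is $N!^{|Q|}$ times itself, which is nonzero. As $M_\emptyset$ is finite over $\Lambda$, we obtain a nonzero eigenform $M_\emptyset\to\cO$ with eigenvalues $x$. This contradicts Proposition~\ref{prop:classical}(1).
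\end{proof}

\section{Reducible pseudocharacters}\label{s:pseudo}

\subsection{Level raising}

\begin{prop}\label{prop:raise}
Let $\fd$ be automorphic of level $Q$ and specialise to $z_0$. Let $\gamma\in H_Q$ be such that $\rho_\fd(\gamma)$ is not regular. Then there are a new prime $q$ with Frobenius $\gamma$ and a point $\fq\in\Supp_{Q\cup\{q\}}$ of dimension at least $d_Q$, specialising to $\fd$, at which $\sigma_q$ is unipotent and $\varphi_q$ is not regular.
\end{prop}
\begin{proof}
Use Lemma~\ref{lem:Ihara} to choose $q_i$ so that $q$ has Frobenius $\gamma$, and $\theta$ kills $\ker\iota$ and $\operatorname{coker}\iota'$ for coefficients killed by $\fm_{\Lambda_Q}^{k_i}$, where $k_i\to\infty$. Form the complexes $C$ and $C_I$ of hyperspecial and Iwahori level at $q$, using one presentation $B$ over $\Lambda_Q$. Invert $p$ and the Hecke operator $\theta$. This does not change the cohomology at points specialising to $z_0$.

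Now $\iota$ is injective and $\iota'$ is surjective, for all coefficients. So
\[
C'=\ker\bigl(\iota':C_I^{S_{N-1}}\to C^{\oplus N}\bigr)
\]
is an exact functor, with support contained in that of $C_I$. An element $\cF$ of $C'$ satisfies $\sum_ju_j^b\,w_j\cF=0$ for $0\leq b<N$, where $w_j$ is the transposition $(j\,N)$. Hence the discriminant of $\varphi_q$ kills $C'$.

On eigenforms at $\fd$, the composite $\iota'\iota$ is $(N-1)!$ times the matrix $(\tr\rho_\fd(\gamma^{a+b}))_{a,b}$. This matrix is singular, as its determinant is the discriminant of $\rho_\fd(\gamma)$. Multiply a nonzero eigenform by a null vector and apply $\iota$. This gives a nonzero element of $H^0C'(B/\fd)$, so $\fd$ is in the support of $C'$. Take for $\fq\subset\fd$ a minimal prime of this support, and apply Lemma~\ref{lem:support}(2),(3).
\end{proof}

\begin{prop}\label{prop:seed}
Some good pro-automorphic point specialises to $x_0$.
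\end{prop}
\begin{proof}
The generic point of the family $z(\kappa_1,\kappa_2)$ is automorphic by Proposition~\ref{prop:classical}(2). Among all $Q$ and all $\fp\in\Supp_Q$ specialising to it, choose one with the fewest blocks. By Lemma~\ref{lem:arcs}(2), $\rho_\fp$ is a large sum of polarised blocks. Let $y$ be a general closed point in the closure of $\fp$.

Suppose there are at least two blocks. Enlarge $Q$ first by a prime $q_0$ with trivial Frobenius, and then by a Taylor--Wiles set for $\rho_y$. Put $\gamma=\varphi_{q_0}$, and let $Z$ be the locus of Lemma~\ref{lem:smooth}(2) in the completion at $y$. A minimal prime $\fp'\subset\fp$ of $\Supp_Q$ has as many blocks as $\fp$, so its branches at $y$ lie in $Z$. It therefore has dimension $d_Q$ and is automorphic.

Let $h$ be the product of the resultants of the characteristic polynomials of $\gamma$ on distinct blocks. It vanishes at $\fp$, where $\gamma$ acts trivially, but by flatness it vanishes on no component of $Z$. On a branch of $\fp'$, choose a component of $h=0$ that contains a branch of $\fp$, and let $\fd\in X_Q$ be the image of its generic point. Then $\fd$ is automorphic. By flatness it lies over a generic point of the divisor $h=0$ in the product of commuting varieties. The divisors on which a single block fails to be regular are stable under scaling the blocks independently, so none lies in $h=0$. Thus at $\fd$ the element $\gamma$ is regular on each block, but not on their sum.

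Let $q$ and $\fq$ be given by Proposition~\ref{prop:raise}. By minimality, $\fq$ has as many blocks as $\fp$. On each block the unipotent element $\sigma_q$ commutes with the regular element $\varphi_q$, so it is trivial. Hence $\fq\in X_Q$, and its branches at $y$ lie in $Z$. They have dimension at least $d_Q$, so they are components of $Z$. But $\gamma$ is not regular at $\fq$, which contradicts flatness.

So $\rho_\fp$ is irreducible. Enlarge $Q$ by a Taylor--Wiles set for $\rho_y$. By Lemmas~\ref{lem:smooth}(1) and \ref{lem:support}(3), a minimal prime of $\Supp_Q$ contained in $\fp$ is the generic point of a component through $y$. Every $\varphi_q$ is regular there. This point specialises to $z_0$, so it is good by Lemma~\ref{lem:local}, and it specialises to $x_0$.
\end{proof}

\subsection{A key lemma}
Let $\gamma_1,\gamma_2,\dots$ be a basis of the Galois group of the composite of all $\Z_p$-extensions of $F$. Define $\chi_s$ by $\chi_s(\gamma_j)=1+s\bigl((\epsilon^{-m/2}\kappa)(\gamma_j)-1\bigr)$. The \emph{Eisenstein arc} is the arc $\chi_s\oplus V\oplus\chi_s^{-c}\epsilon^{-m}$ through $x$. It converges on the closed unit disc, and its value at $s=1$ is $x_0$. Its generic point therefore specialises to both $x$ and $x_0$.

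\begin{lemma}\label{lem:lift}
Let $o\in\{x,x_0\}$ and let $\rho_1,\rho_2$ be arcs through $o$, defined on $\Gamma_Q$. Suppose that both generic fibres are irreducible and large, or that both arcs are the Eisenstein arc. Then there are $Q'\supset Q$ and polarised deformations $\tilde\rho_1,\tilde\rho_2$ of $o$ to $E[[s,u]]$, defined on $\Gamma_{Q'}$, such that:
\begin{enumerate}
\item $\tilde\rho_j\equiv\rho_j\bmod u$, and $\tilde\rho_j|_{G_v}$ is conjugate to $\rho_j|_{G_v}$ for $v\in S\cup Q$;
\item the matrices $1,\tilde\rho_j(\varphi_q),\tilde\rho_j(\sigma_q)$ are linearly dependent for $q\in Q'\setminus Q$;
\item $\tilde\rho_1\equiv\tilde\rho_2\bmod s$, and the generic fibre of this common arc is irreducible and large.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\fg=\ad o$. Glue the arcs to a deformation $\rho_A$ over $A=E[[s_1,s_2]]/(s_1s_2)$.

We use the following consequence of Poitou--Tate duality. Let $T$ be a set of new primes whose Frobenius elements are trivial in $\Gamma_Q$, and $M$ a $\Gamma_Q$-module. Every $Y\in M^T$ is the tuple of values on the $\sigma_q$ of a cocycle $w_Y$ on $\Gamma_{Q\cup T}$ that is locally trivial at $S\cup Q$. Indeed, the obstruction is the functional $\psi\mapsto\sum_q\langle\psi(\varphi_q),Y_q\rangle$ on $H^1(\Gamma_Q,M^\vee(1))$, which is zero. Two choices of $w_Y$ differ by a cocycle on $\Gamma_Q$, so $w_Y(\varphi_q)$ is a well-defined linear function of $Y$.

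\emph{Step 1: a cocycle with large image.} Write $\fg=\bigoplus W_j$ with $W_j$ absolutely irreducible. Choose primes $q^{(1)},q^{(2)},\dots$ in turn, each with trivial Frobenius in the group ramified at $Q$ and at its predecessors. Apply the remark above to $W_j$ and $q^{(j)}$, and take for $Y$ an eigenvector of $Y\mapsto w_Y(\varphi_{q^{(j)}})$. Let $w$ be the sum of the resulting cocycles and $Q_1=\{q^{(j)}\}$. Then $w$ is locally trivial at $S\cup Q$, and $w(\varphi_q)\in E\,w(\sigma_q)$ for $q\in Q_1$. The values of $w$ on $\mathcal N=\ker(\Gamma_{Q\cup Q_1}\to\Gamma_Q)$ span $\fg$.

Let $\mathcal N'$ be a normal subgroup, acting trivially on $\fg$ and $\fg(1)$, on which the values of $w$ span $\fg$. Let $\psi$ be a cocycle with values in $\fg(1)$. By \eqref{eq:weights}, the span of $(\psi,w)(\mathcal N')$ is the direct sum of its two projections. Hence
\begin{equation}\label{eq:detect}
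\psi|_{\mathcal N'}\neq0\ \Longrightarrow\ \tr(\psi(\gamma)w(\gamma))\neq0\text{ for some }\gamma\in\mathcal N'.
\end{equation}
For a new prime $q$ with Frobenius in $\mathcal N'$, put $\lambda_q(\psi)=\tr(\psi(\varphi_q)w(\varphi_q))$.

\emph{Step 2: extension along the arcs.} By \eqref{eq:detect} there is a set $Q_2$ with Frobenius elements in $\mathcal N$ such that the $\lambda_q$ cut out $H^1(\Gamma_Q,\fg(1))$ inside $H^1(\Gamma_{Q\cup Q_1},\fg(1))$. Let $T=Q_1\cup Q_2$. We seek $Y\in(\ad\rho_A)^T$, with $Y_q=w(\sigma_q)$ for $q\in Q_1$, and $t\in A^{Q_2}$ such that
\[
w_Y(\varphi_q)=w(\varphi_q)\quad(q\in Q_1),\qquad Y_q=t_q\,w_Y(\varphi_q)\quad(q\in Q_2).
\]
Modulo $\fm_A$ these equations are solved by taking $Y_q=t_q=0$ for $q\in Q_2$.

We claim that their linearisation is surjective. The second set gives $\delta Y_q=\delta t_q\,w(\varphi_q)$, so we must show that $\delta t\mapsto(w_{\delta Y}(\varphi_q))_{q\in Q_1}$ is onto. A tuple orthogonal to the image has the form $(\psi(\sigma_q))_{q\in Q_1}$ with $\psi\in H^1(\Gamma_{Q\cup Q_1},\fg(1))$. Global reciprocity for $\psi\cup w_{\delta Y}$ gives $\lambda_q(\psi)=0$ for all $q\in Q_2$. So $\psi$ is unramified at $Q_1$, which proves the claim.

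Hensel's lemma now gives a cocycle $w_A$ with values in $\ad\rho_A$. It is locally trivial at $S\cup Q$, and its values on $\varphi_q$ and $\sigma_q$ are proportional for $q\in T$. Its reduction differs from $w$ by a cocycle on $\Gamma_Q$, and we rename it $w$.

\emph{Step 3: a deformation problem.} We fix local lifts to $A[[u]]$ at $\Sigma=S\cup Q\cup T$. At $S\cup Q$ we take $\rho_A$. At $q\in T$ we send $\varphi_q,\sigma_q$ to the commuting matrices $1+uw_A(\varphi_q)$ and $1+uw_A(\sigma_q)$.

Let $Q_3$ be the union of Taylor--Wiles sets for the two generic fibres, viewed on $\Gamma_{Q\cup T}$. In the Eisenstein case let $Q_3=\emptyset$. For a further set $Q_4$, to be chosen, we impose
\[
\sigma_q=1+t_q\varphi_q\quad(q\in Q_3),\qquad\sigma_q=1+t_q(\varphi_q-1)\quad(q\in Q_4).
\]
Apply Lemma~\ref{lem:presentation}, with the $t_q$ adjoined to the base ring. The space $\cW=H^1(\Gamma_{Q\cup T},\fg(1))^\vee$ does not depend on $Q_3$ or $Q_4$. Write the equation as $\Theta(u,y,t)=0$, where $y$ now includes the $t_q$ with $q\in Q_3$, and $t=(t_q)_{q\in Q_4}$. We take the other coordinates $y$ to be linear combinations of matrix entries of the lift and of the identifications. We translate them so that $y=t=0$ is the solution $(1+uw_A)\rho_A$ modulo $u^2$.

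Restrict to one branch of $A$, with parameter $s$. Put $J=\partial\Theta/\partial y$, evaluated at $u=y=t=0$. In the irreducible case the dual Selmer group over $E((s))$ vanishes, by the choice of $Q_3$. By the Greenberg--Wiles formula, the kernel of $J$ over $E((s))$ then has codimension $\dim\cW$. So the image of $J$ contains $s^a\cW[[s]]$ on both branches, for some $a$. We may take $a$ independent of $Q_4$: it is determined by the torsion in the module of differentials of the problem at $t=0$, in which $Q_4$ plays no role.

Let $\mathcal N'\subset\Gamma_{Q\cup T,F}$ be the kernel of $\epsilon$ and $\rho_A\bmod\fm_A^{a+1}$. In the Eisenstein case, let it be the kernel of $V$ and of all $\Z_p$-extensions of $F$. By Lemma~\ref{lem:inflation} and \eqref{eq:weights}, restriction to $\mathcal N'$ is injective on $\cW^\vee$. By \eqref{eq:detect} we can choose $Q_4$, with Frobenius elements in $\mathcal N'$, so that the $\lambda_q$ form a basis of $\cW$.

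\emph{Step 4: solving the equation.} On each branch $\Theta$ has three properties.
\begin{itemize}
\item $\Theta(u,0,0)\equiv0\bmod u^2$, by our choice of coordinates.
\item $\Theta(0,0,t)\equiv0\bmod s^{a+1}$, because modulo $s^{a+1}$ the arc satisfies the conditions at $Q_4$ for every $t$. In the Eisenstein case $\Theta(0,0,t)=0$.
\item At $s=y=0$, the coefficient of $ut_q$ is a nonzero multiple of $\lambda_q$. Indeed, $(1+uw)o$ fails the condition at $q$ by $ut_qw(\varphi_q)$, and the obstruction is given by the local pairing.
\end{itemize}
By the second property there is a matrix $U(s)$ with $sJU+\partial_t\Theta(0,0,0)=0$. In the Eisenstein case we take $U=0$. Substitute $t=u\tau$ and $y=usU\tau$. The terms linear in $u$ cancel, and we obtain $\Theta=u^2\Theta'$ with
\[
\Theta'\in\cW\otimes E[\tau][[s,u]],\qquad\Theta'|_{s=u=0}=\text{constant}+\sum_{q\in Q_4}c_q\tau_q\lambda_q,\quad c_q\neq0.
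\]
By Hensel's lemma, $\Theta'=0$ has a unique solution $\tau(s,u)$. It defines $\tilde\rho_j$, and (1) and (2) hold by construction.

At $s=0$ the equation is $\Theta(u,0,u\tau)=0$ on both branches, so the two solutions agree. The common arc is $(1+uw)o$ modulo $u^2$. The values of $w$ on $\ker(\Gamma_{Q'}\to\Gamma_Q)$ are Zariski dense in $\fg$, so this subgroup supplies regular elements that span the matrix algebra over $E((u))$. This proves (3).
\end{proof}

\subsection{Families through the Eisenstein point}

\begin{prop}\label{prop:automorphy}
Every good point that specialises to $x$ is pro-automorphic.
\end{prop}
\begin{proof}
Let $\fp_1,\fp_2$ be good points that specialise to the same $o\in\{x,x_0\}$, with $\fp_1$ pro-automorphic. We claim that $\fp_2$ is pro-automorphic. By Lemma~\ref{lem:arcs}(1), choose arcs $\rho_j$ through $o$ whose generic points are good specialisations of $\fp_j$, and apply Lemma~\ref{lem:lift}. We identify each family with its generic point in $X_{Q'}$. The common arc $\rho_0$ is good by Lemma~\ref{lem:local}, since it agrees with $o$ locally at $S\cup Q$. Pro-automorphy now passes along the chain
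\[
\fp_1,\quad\rho_1,\quad\tilde\rho_1,\quad\rho_0,\quad\tilde\rho_2,\quad\rho_2,\quad\fp_2,
\]
alternately by specialisation and by Proposition~\ref{prop:propagate}. This proves the claim.

Apply Lemma~\ref{lem:lift} to the Eisenstein arc, and let $\mathfrak e$ be the generic point of the resulting family. It specialises to $x$ and to $x_0$. It is good, by Lemma~\ref{lem:local} and the openness of the normal locus. By Proposition~\ref{prop:seed} and the claim at $x_0$, it is pro-automorphic. The claim at $x$ finishes the proof.
\end{proof}

\section{Vanishing of the Selmer group}\label{s:end}

\begin{prop}\label{prop:family}
If $H^1_f(F,V)\neq0$, then some good marked point specialises to $x$.
\end{prop}
\begin{proof}
\emph{Step 1: a nonsplit representation.} Let $\beta\neq0$ be a Selmer class. It is locally trivial by \eqref{eq:local}. Let $P^-$ be the stabiliser of the flag $\epsilon^{-m}\subset\epsilon^{-m}\oplus V$ in $x$, with Lie algebra $\fh$. This flag is opposite to the ordinary one. As a $G_{F^+}$-group, the unipotent radical of $P^-$ is a central extension of $\operatorname{Ind}_F^{F^+}V$ by a totally odd character $\nu$ with $\nu|_{G_F}=\epsilon^{-m}$.

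By Soul\'e's theorem $H^2(G_{F^+,S},\nu^{-1}(1))=0$. As $\nu^{-1}(1)$ is totally even, the Euler characteristic formula gives $H^1(G_{F^+,S},\nu^{-1}(1))=0$. By duality, $\beta$ lifts to a locally trivial cocycle with values in the unipotent radical. We obtain a $P^-$-valued polarised representation $x'$ with semisimplification $x$, locally conjugate to $x$ at $S$. Its two successive extensions are $\beta$ and its conjugate dual, so its only proper nonzero stable subspaces are those of the flag.

\emph{Step 2: the choice of primes.} Let $\mathfrak a\subset\fh$ be the span of $x'(H_\emptyset)$. On $H_\emptyset$ the representation $V$ is irreducible and nontrivial, so both extensions remain nonsplit. Hence $\mathfrak a$ is the subalgebra of codimension one on which the two scalar diagonal entries agree.

Consider first order $P^-$-valued deformations of $x'$. At $v\mid p$, a deformation in $\cX_v$ preserves two opposite flags, so it splits. Its class lies in
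\[L_v=H^1(G_v,E)\oplus H^1_g(G_v,\ad V)\oplus H^1(G_v,E).\]
At the other $v\in S$ put $L_v=H^1(G_v,\fh)$. This has dimension $h^0(G_v,\fh)$, since $H^2(G_v,\fh)=0$ by purity. The dual Selmer group in $H^1(\Gamma_\emptyset,\fh^\vee(1))$ is finite-dimensional. We can thus choose $Q$ so that, with the marked condition at $Q$, every dual Selmer class satisfies
\[
\langle\psi(\gamma),x'(\gamma)\rangle=0\qquad\text{for all }\gamma\in H_\emptyset.
\]
Translating $\gamma$ by the kernel of $(x',\epsilon)$ shows that $\psi$ maps this kernel into $\mathfrak a^\perp(1)$. The weights of $\fh^\vee(1)$ are negative and those of the unipotent radical are positive. By Lemma~\ref{lem:inflation}, $\psi$ comes from a class in $H^1(\Gamma_\emptyset,\mathfrak a^\perp(1))$. That class is locally trivial at $S$, since $L_v$ surjects onto $H^1(G_v,\fh/\mathfrak a)$. As $\mathfrak a^\perp(1)\simeq E(1)$ over $F$, it lies in $\cO_F^\times\otimes E$. So the dual Selmer group has dimension at most $f-1$.

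\emph{Step 3: dimensions.} Let $R'$ classify the polarised lifts of $x'$ to $\Gamma_Q$ that lie in $\cX_v$ for $v\in S$ and are marked at $Q$. By Lemmas~\ref{lem:presentation} and \ref{lem:local},
\[
\dim R'\geq N^2+|Q|+2f.
\]
At a reducible point of $\Spec R'$, a stable subspace specialises to a member of the flag of $x'$. By self-duality there is then a stable line. It is isotropic, since $\epsilon^{-m}$ is not its own conjugate dual. So the reducible locus is covered by the conjugates of $P^-$-valued lifts.

The fixed space of a complex conjugation on $\fh$ is the stabiliser of an isotropic line in $\mathfrak{so}_N$, of dimension $1+n+\binom n2$. By the Greenberg--Wiles formula and Step 2, the reducible locus has dimension at most
\[
N^2+|Q|+f\Bigl(2+\tbinom n2\Bigr)-f\Bigl(1+n+\tbinom n2\Bigr)+(f-1)=N^2+|Q|+2f-nf-1.
\]
Hence some point of $\Spec R'$ is irreducible. Its image in $X_Q$ is marked and specialises to $x$. It is good by Lemmas~\ref{lem:arcs}(2) and \ref{lem:local}.
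\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $H^1_f(F,V)\neq0$. The point given by Proposition~\ref{prop:family} is pro-automorphic by Proposition~\ref{prop:automorphy}, which contradicts Theorem~\ref{thm:rigid}. So $H^1_f(F,V)=0$, and this descends to the original field. By Poitou--Tate duality, $H^2(G_{F,S},V^\vee(1))$ then injects into $\bigoplus_{v\in S}H^0(F_v,V)^\vee$, which vanishes by \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Let $A$ be the curve. The degree $i$ cohomology of a power of $A$ is a sum of Tate twists of symmetric powers of $H^1(A)$, with Hodge--Tate weights in $[0,i]$. If $A$ has no complex multiplication, these are strongly irreducible by Serre's open image theorem and potentially automorphic by \cite[Thm.~5.4.1]{BLGGT14}. Otherwise they become sums of algebraic Hecke characters over a CM field, and such characters are polarisable. In both cases Theorem~\ref{thm:main} applies to the duals of the twists with $j>i+1$.

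(2) The first equality follows from the theorem and the Greenberg--Wiles formula. For the second, $s=0$ lies strictly to the left of the critical strip, so the completed $L$-function is finite and nonzero there. Each of its $n[F:\Q]/2$ gamma factors has a simple pole at $s=0$.

(3) Work over $F'=F(\mu_{2p})$. For large $j$ the theorem gives $H^2(G_{F',S},V(j))=0$. Hence $H^2(G_{F',S},(V/T)(j))=0$, since $G_{F',S}$ has $p$-cohomological dimension two. By the Hochschild--Serre spectral sequence, the discrete module $H^2(G_{F(\mu_{p^\infty}),S},V/T)(j)$ has no invariants under $\mathrm{Gal}(F(\mu_{p^\infty})/F')\simeq\Z_p$. It is therefore zero.
\end{proof}

\begin{thebibliography}{ACHTW26}
\bibitem[ACHTW26]{ACHTW26} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem[AGI+24]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.
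\bibitem[All16]{All16} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[Bar07]{Bar07} F. Bars, \emph{On Jannsen's conjecture for Hecke characters of imaginary quadratic fields}, Publ. Mat. (2007), 29--42.
\bibitem[BC09]{BC09} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[CG18]{CG18} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
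\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations 1, 2014.
\bibitem[CHT08]{CHT08} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[DT26]{DT26} A. Dotto, J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[EH14]{EH14} M. Emerton, D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'ENS 47 (2014).
\bibitem[FKP22]{FKP22} N. Fakhruddin, C. Khare, S. Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022).
\bibitem[Ger19]{Ger19} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).
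\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HR08]{HR08} S. Hamblen, R. Ramakrishna, \emph{Deformations of certain reducible Galois representations II}, Amer. J. Math. 130 (2008).
\bibitem[Jan89]{Jan89} U. Jannsen, \emph{On the $l$-adic cohomology of varieties over number fields and its Galois cohomology}, in Galois groups over $\Q$, Springer, 1989.
\bibitem[Kat04]{Kat04} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[Kin01]{Kin01} G. Kings, \emph{The Tamagawa number conjecture for CM elliptic curves}, Invent. Math. 143 (2001).
\bibitem[KMSW14]{KMSW14} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Lab11]{Lab11} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
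\bibitem[LRZ21]{LRZ21} D. Loeffler, R. Rockwood, S. L. Zerbes, \emph{Spherical varieties and $p$-adic families of cohomology classes}, arXiv:2106.16082.
\bibitem[NT23]{NT23} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pan22]{Pan22} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Ree91]{Ree91} M. Reeder, \emph{Old forms on $\GL_n$}, Amer. J. Math. 113 (1991).
\bibitem[Rib84]{Rib84} K. Ribet, \emph{Congruence relations between modular forms}, Proc. ICM Warsaw, 1984.
\bibitem[Ric79]{Ric79} R. Richardson, \emph{Commuting varieties of semisimple Lie algebras and algebraic groups}, Compositio Math. 38 (1979).
\bibitem[Sch18]{Sch18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
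\bibitem[Sou81]{Sou81} C. Soul\'e, \emph{On higher $p$-adic regulators}, Lecture Notes in Math. 854, 1981.
\bibitem[SW99]{SW99} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Swe20]{Swe20} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.
\bibitem[Vig05]{Vig05} M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline{\mathbb F}_p$-representations}, Math. Ann. 331 (2005).
\bibitem[WE18]{WE18} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Yan25]{Yan25} X. Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.
\end{thebibliography}
\end{document}
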